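# Convergent Renormalization for the Whole Spectrum of Weakly Interacting Random Majorana Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Kitaev chain with weak interactions between even numbers of consecutive Majorana fermions, the second-order RSRG-X rules [C. Monthus, arXiv:1712.02092] are replaced by an exact and convergent renormalization. Its output is a free Kitaev chain whose $2^N-1$ excitation energies agree with those of the interacting chain within a factor $e^{\pm C\lambda}$, where $\lambda$ is the interaction strength. This bound is uniform in the size and in the couplings, and holds for interactions of either sign. It yields an error bound for RSRG-X at every level. It also yields the infinite-disorder distribution of the gap for attractive or repulsive interactions, however weak the disorder.

## I. Introduction

Strong Disorder Renormalization [1,2] describes the random Kitaev chain by pairing the most strongly coupled Majorana fermions, and the RSRG-X procedure [3] extends this idea to excited states. Monthus [4] obtained closed RSRG-X rules in the presence of consecutive-parity interactions. These rules stop at second order and carry no error estimate. They also generate couplings of ever higher order, so they do not decide whether the interactions matter at low energy.

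This question has been controversial. Fisher [2] expected the interactions to be irrelevant. Numerical studies [5,6] found localization for repulsive interactions, and Ref. [6] attributed it to a relevant operator. The later simulations of Chepiga and Laflorencie [7] support stability. At high energy density, the critical point is instead believed to be unstable [8].

The available rigorous methods address other situations: gapped free fermions [9], periodic or quasi-periodic Ising models [10], and Many-Body-Localization under an assumption on level statistics [11]. The aim here is to renormalize the chain of Ref. [4] to all orders, for an arbitrary realization of the couplings.

Section II states the results. Section III studies the free chain, and Sections IV and V construct the renormalization. Section VI deduces the bound on the spectrum, which Section VII applies to RSRG-X and to random chains. Section VIII concludes. Two estimates are proved in the Appendices.

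## II. Notations and results

### A. Majorana chain with consecutive-parity interactions

For $2N$ Majorana operators, let $P_{[j,j+2k-1]}=i^k\gamma_j\cdots\gamma_{j+2k-1}$ and

$$H=\frac12\sum_xK_xP_{[x,x+1]}+\sum_{k\ge2}\sum_jg_{j,k}P_{[j,j+2k-1]},\qquad 0<K_x\le1. \tag{1}$$

The real couplings $g_{j,k}$ have arbitrary signs and satisfy

$$|g_{j,k}|\le\lambda\,\kappa^{k-2}K_jK_{j+1}\cdots K_{j+2k-2}. \tag{2}$$

For the simplest model of Ref. [4], with two- and four-Majorana terms only, it suffices that $|g|\le\lambda K_{\min}^3$. The levels of $H$, with multiplicity, are $E_0\le E_1\le\cdots$.

### B. Comparison of the whole spectrum with a free chain

**Result A.** *There are absolute constants $\lambda_0,\kappa,C>0$ with the following property. For $\lambda\le\lambda_0$, every $N$ and all couplings obeying Eq. (2), there is a free Kitaev chain with couplings $K_x^*=K_xe^{\varphi_x}$, $|\varphi_x|\le C\lambda$, whose levels $E_a^*$ satisfy*

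$$e^{-C\lambda}\le\frac{E_a-E_0}{E_a^*-E_0^*}\le e^{C\lambda},\qquad a=1,\dots,2^N-1. \tag{3}$$

*The correction $\varphi$ is defined for chains of any length. If one bond and the interactions containing it are removed, the corrections $\varphi^{\rm cut}$ of the two pieces satisfy*

$$\sum_x|\varphi_x-\varphi_x^{\rm cut}|\le C\lambda. \tag{4}$$

The norm of the perturbation can be of order $\lambda N$, whereas Eq. (3) controls gaps of order $e^{-\sqrt N}$ or smaller.

### C. Error bound for RSRG-X

Apply to $K^*$ the free rule of Ref. [4], which decimates the largest coupling $K_x$ and joins its neighbors by

$$K_{x-1}K_{x+1}/K_x. \tag{5}$$

Let $\mathcal E_a^{RG}$ be the $2^N$ sums of subsets of the $N$ decimated couplings, in increasing order.

**Result B.** *Under the same assumptions, for every $a\ge1$,*

$$\left|\ln(E_a-E_0)-\ln\mathcal E_a^{RG}\right|\le2\ln(2N)+C\lambda. \tag{6}$$

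### D. Infinite-disorder criticality

Let the $K_x$ be i.i.d., with $0<\sigma^2={\rm Var}\ln K<\infty$, and let

$$g_{j,k}=\xi_{j,k}\,(K_j\cdots K_{j+2k-2})^\eta,\qquad\eta\in\{0,1\}. \tag{7}$$

The sequences $(\xi_{j,k})_k$ are i.i.d. in $j$, possibly deterministic, and independent of $K$. Assume that Eq. (2) holds almost surely with $\lambda\le\lambda_0$.

**Result C.** *There is $\sigma_*=\sigma+O(\lambda)$, with $\sigma_*\ge(1-C\lambda)\sigma>0$, such that for $s>0$*

$$\lim_{N\to\infty}\mathbb P\left[\frac{-\ln(E_1-E_0)}{\sigma_*\sqrt{2N}}\le s\right]=\frac4\pi\sum_{m\ge0}\frac{(-1)^m}{2m+1}e^{-(2m+1)^2\pi^2/8s^2}. \tag{8}$$

This is the distribution found by Fisher and Young [12] for the free chain. The choice $\eta=0$ covers the ensembles of Refs. [6,7] at small interaction.

## III. Geometry of the free chain at a given frequency

In Sections III–V and the Appendices, $K_x\in(0,2]$ denotes the reference couplings $K^*$, on a chain of any length. The constants $c,C$, and those implied by $\lesssim$, are absolute and may change from line to line. The constants $C_L$ may depend on a scale factor $L$, which will be fixed once and for all.

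### A. Resolvent

Let $A$ be the antisymmetric matrix with $A(x,x+1)=K_x$. Its singular values are the single-fermion energies. For $\omega>0$, set

$$R_\omega=(\omega+A)^{-1},\qquad\Gamma_\omega=\omega^2(\omega^2-A^2)^{-1}. \tag{9}$$

The matrix $\Gamma_\omega$ has nonnegative entries. It is the part of $\omega R_\omega$ that connects sites of the same parity.

The determinant $Z_I=\det(\omega+A_I)$ on an interval $I$ is a polynomial in $\omega$ with nonnegative coefficients and with the parity of $|I|$. Write $Z$ for the whole chain, and define

$$u_x=\frac{Z_{<x}}{K_1\cdots K_{x-1}},\qquad v_x=\frac{\omega K_1\cdots K_{x-1}Z_{>x}}{Z}. \tag{10}$$

Cramer's rule and the three-term recursion for $Z_I$ give

$$\omega|R_\omega(x,y)|=u_xv_y\quad(x\le y),\qquad K_x(u_xv_{x+1}+u_{x+1}v_x)=\omega. \tag{11}$$

Away from the ends, $Au=\omega u$ and $Av=-\omega v$. Everywhere, $A^2u\le\omega^2u$ and $A^2v\le\omega^2v$.

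We shall use

$$\mu_x=\rho_x^2=u_xv_x=\Gamma_\omega(x,x),\quad t_x=\tfrac12\ln\frac{u_x}{v_x},\quad\ell(x,y)=|t_x-t_y|,\quad d(x,y)=\sum_{x<z\le y}\mu_z. \tag{12}$$

Here $\rho_x$ is the size of the field, $\ell$ measures the exact decay of the propagator, and $d$ counts the modes below $\omega$. Since $\mu\le1$, one has $\sum_y\mu_ye^{-cd(x,y)}\lesssim1$.

For $x<y$,

$$\frac{\omega Z_{(x,y)}}{K_x\cdots K_{y-1}}=2\rho_x\rho_y\begin{cases}\cosh(t_y-t_x)&\text{opposite parities},\\ \sinh(t_y-t_x)&\text{same parity}.\end{cases} \tag{13}$$

Indeed, both sides obey the recursion of $u$ in $y$, with the same initial values.

### B. Change of frequency

The derivative $\omega\partial_\omega\ln Z_I$ is the trace of $\Gamma_\omega$ for the isolated interval $I$. Isolating $I$ changes $R_\omega$ by an operator of rank at most 4 and norm at most $2/\omega$. Hence, for $x<y$,

$$\omega\partial_\omega\ln Z_{(x,y)}=d(x,y)+O(1),\qquad\omega\partial_\omega(t_y-t_x)=d(x,y)+O(1). \tag{14}$$

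A prime will denote the frequency $\omega/L$. Since $\mu$ increases with $\omega$ and $\mu/\omega^2$ decreases, $\alpha_x=\rho_x'/\rho_x$ lies in $[1/L,1]$. Five properties follow.

- **(P1)** For opposite parities, $\alpha_x\alpha_ye^{\ell'-\ell}\le2/L$.
- **(P2)** For equal parities, $\ell'\le\ell$ and $\alpha_x\alpha_y(1-e^{-2\ell'})e^{\ell'-\ell}\le L^{-2}$.
- **(P3)** In all cases, $\ell'\le\ell-d'\ln L+C(1+\ln L)$.
- **(P4)** If $x<y$ and $t_y\le t_x$, then $d(x,y)\le C$.
- **(P5)** The weight $w(x,y)=(\rho_y/\rho_x)e^{\ell}=\max(u_y/u_x,v_y/v_x)$ obeys $w'\le w$ for equal parities and $w'\le2Lw$ otherwise.

The product bounds in (P1) and (P2) follow from Eq. (13) and the positivity and parity of $Z_{(x,y)}$. Integrating Eq. (14), with Eq. (13) for opposite parities, gives (P3). Differentiating Eq. (13) gives $\tanh(t_y-t_x)\,(d+O(1))=d+O(1)$, hence (P4).

The ratio $K_xK_{x+1}u_{x+2}/u_x=K_x^2+\omega Z_{\le x}/Z_{<x}$ increases with $\omega$, and so does $v_x/v_{x+2}$. This proves the remaining statements for equal parities. The last part of (P5) follows from (P1).

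### C. Norm and envelope of the kernels

Fix a frequency $\Omega$, and write $p=(x,\tau)$ for a point in space and imaginary time. For a kernel $O$ invariant under time translations, let $\|O\|$ be the larger of

$$\sup_x\sum_y\int d\tau\,|O(x,y;\tau)|\,w(x,y)\,e^{\Omega|\tau|} \tag{15}$$

and the same expression for $O^T$. This norm is submultiplicative. For static matrices the time integral is omitted. The full rate $\ell$ is needed here: a perturbation that crossed a long barrier more easily than the free fermions would dominate the gap.

For $2\omega\le\Lambda\le4\omega$, Eqs. (11) and (14) give $\Lambda|R_\Lambda(x,y)|\lesssim u_xv_ye^{-cd(x,y)}$ for $x\le y$. The recursion telescopes to $\sum_{y<x}u_y^2=K_{x-1}u_{x-1}u_x/\omega$, and similarly for $v$. With Eq. (11), this yields

$$\Lambda|R_\Lambda|u\lesssim u,\qquad\Lambda|R_\Lambda|v\lesssim v. \tag{16}$$

Now set $\Lambda=4\Omega$, $\Delta=-\partial_\tau^2-A^2$, $S=(1+\Delta/\Lambda^2)^{-1}$ and $F=S^{10}$. The kernels $\Omega^{-j}\partial_\tau^jF$ and $\Omega^{-j-1}A\partial_\tau^jF$, for $j\le4$, are bounded by a constant times the *envelope*

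$$\Omega\,\rho_x\rho_y\,e^{-\ell(x,y)-cd(x,y)-2\Omega|\tau|}. \tag{17}$$

To see this, write $F\propto\int_0^\infty ds\,s^9e^{-s}e^{sA^2/\Lambda^2}e^{s\partial_\tau^2/\Lambda^2}$. The first heat kernel has nonnegative entries. The $j$-th derivative of the second is $\lesssim\Lambda^{j+1}s^{-(j+1)/2}e^{s/2-2\Omega|\tau|}$. Thus $|\partial_\tau^jF|\lesssim\Omega^{j+1}e^{-2\Omega|\tau|}\Gamma_{2\Omega}$, and (P3) gives Eq. (17).

For the factor $A$, write $F=\Gamma_\Lambda(S^9+\partial_\tau^2F/\Lambda^2)$. Apply Eq. (16) at $\omega=3\Omega/2$ to $A\Gamma_\Lambda$, and use (P3) again.

## IV. Exact renormalization step

### A. Grassmann integral

Give the interacting chain the bare couplings $K_x(1+\nu_{0,x})$, where $\nu_0$ is to be determined. Let $A[\nu]$ be the antisymmetric matrix with entries $\nu_xK_x$. With $\gamma=\sqrt2e^{-i\pi/4}\psi$, the ratio of the interacting and free partition functions is

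$$\int d\mu_G\,e^{-V},\qquad V=\int d\tau\Big[\tfrac12\psi^TA[\nu_0]\psi+\sum_{j,k}2^kg_{j,k}\psi_j\cdots\psi_{j+2k-1}\Big]. \tag{18}$$

The covariance is $G=D^{-1}$, with $D=\omega+A$ and $\omega=-i\partial_\tau$. Identities between Grassmann integrals are understood as identities of power series, whose convergence is proved below.

Two symmetries are preserved throughout. The Fourier kernels are real for real couplings. The action is invariant under $\psi_x(\tau)\to i(-1)^x\psi_x(-\tau)$, so a quadratic kernel is odd in $\omega$ between equal parities and even in $\omega$ between opposite parities.

Set $\Omega_k=L^{-k}$ and $\beta=L^{k_*}$, and let $F_k$ be the operator $F$ at $\Omega_k$. We integrate first the covariance $C_{-1}=G(1-F_0^3)$, and then use

$$GF_k=C_k+B\,(GF_{k+1})\,B,\qquad B=F_{k+1},\qquad C_k=G(F_k-F_{k+1}^3). \tag{19}$$

Up to a constant, the effective interaction becomes

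$$\widetilde V_{k+1}(\psi)=-\ln\int d\mu_{C_k}(\zeta)\,e^{-V_k(\zeta+B\psi)}. \tag{20}$$

Within one step, $\Omega=\Omega_k$ and $\Omega'=\Omega_{k+1}$.

### B. Norm of the interactions

For a finite set $P$ of points, let $|P|$ be the length of the shortest tree connecting them, with extra vertices allowed, in the metric $\ell(x,y)+\Omega|\tau-\tau'|$. Its vertices can be placed on sites of $P$, and its edges taken horizontal or vertical. For the antisymmetric kernel of degree $m$, define

$$\|V_m\|=\sup_x\frac1{\Omega\mu_x}\int\frac{dp_2\cdots dp_m}{(m-1)!}\,|V_m(p_1,\dots,p_m)|\,e^{|P|}\prod_{i=1}^m\rho(p_i), \tag{21}$$

where $p_1=(x,0)$. Set $\|V\|_h=\sum_mh^m\|V_m\|$. A quadratic term $\frac12\psi^TQ\psi$ has $\|V_2\|=\|Q\|/\Omega$.

We use the fermionic tree formula [13]. It writes the cumulant of order $j$ as a sum over trees on $j$ vertices, with one covariance for each edge and a Pfaffian for the remaining contractions. In this Pfaffian, the covariance $\mathcal C$ is multiplied by a positive semidefinite matrix with unit diagonal, indexed by the vertices.

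Suppose these Pfaffians are bounded by $\prod b\rho(p)$. The length $|P|$ is subadditive along trees, so summation from the leaves gives

$$\Big\|\frac1{j!}\langle V;\dots;V\rangle\Big\|\le\left(C\Omega\|\mathcal C\|/b^2\right)^{j-1}\|V\|^j, \tag{22}$$

where the $\zeta$ legs on the right carry the weight $2b$.

All our covariances satisfy these assumptions, with $b$ and $\Omega\|\mathcal C\|$ at most $C_L$.

(i) In $C_k=(\omega-A)(F_k-F_{k+1}^3)/\Delta$ the pole cancels. What remains is a finite combination of the kernels $(\omega-A)F_kS_{k+1}^j$ with $j\ge1$, so $\|C_k\|'\le C_L/\Omega'$. Since $D$ is normal, the diagonal of $(C_k^\dagger C_k)^{1/2}$ is at most $C_L\mu_x'$. Gram's inequality then bounds the Pfaffians.

(ii) The last covariance $GF_{k_*}$ is treated likewise, since the Matsubara frequencies obey $|\omega|\ge\pi\Omega_{k_*}$.

(iii) The covariance $C_{-1}$ is a finite sum of terms $(\omega-A)S_0^j/\Lambda^2$, and has bounded norm. It equals $\omega/(\omega^2+1)$ plus a Gram kernel of order $\omega^{-2}$. The first term is the thermal propagator of a Majorana fermion in an isolated pair, so its Pfaffians are bounded by Hölder's inequality for traces [14].

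### C. Irrelevance of all the interactions

Appendix A proves the main estimate. For any $r,\delta>0$ and all sufficiently large $L$,

$$\|V_m(B\psi)\|'\le\tfrac r2\,\delta^m\|V_m\|\qquad(m\ge4). \tag{23}$$

It also proves that, for any $m\ge2$, applying $B$ to only $m_1$ of the legs costs at most $C_L\delta^{m_1}C^{m-m_1}$.

The number $r$ is a small absolute constant, fixed in Appendix B. We then choose $\delta$ small, $L$ large, $h\gg b$, and $\kappa$ small, in this order. At $\Omega_0=1$, Eq. (13) gives $e^{\ell(x,y)}\lesssim\prod_{x\le z<y}(3/K_z)$. So Eq. (2) makes the initial interaction of norm at most $C_L\lambda$.

Write $V_k=\frac12\psi^TQ_k\psi+U_k$, where $U_k$ has degree at least four. In the linear term of Eq. (20), self-contractions only reduce $h$ to $h-b$, and Eq. (23) then applies. In the higher cumulants, first apply $B$ to the external legs, then use Eq. (22). A purely quadratic $V_k$ remains quadratic. For small $\|V_k\|_h$, we therefore obtain

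$$\|\widetilde U_{k+1}\|'_{2h}\le\left(\tfrac r2+C_L\|V_k\|_h\right)\|U_k\|_h, \tag{24}$$

$$\widetilde Q_{k+1}=BQ_k(1+C_kQ_k)^{-1}B+O(C_L\Omega\|U_k\|_h). \tag{25}$$

## V. Flow of the quadratic terms

### A. Expansion at low frequency

We represent quadratic kernels on the whole time axis, and antiperiodize them when they are used. This respects products and does not increase norms. Expand

$$Q=Q^{(0)}+\omega Q^{(1)}+\omega^2Q^{(2)}+\cdots$$

The matrix $Q^{(1)}$ connects equal parities, while $Q^{(0)}$ and $Q^{(2)}$ connect opposite parities.

In $BQB$, the Taylor remainder puts three time derivatives on $B$ and gains $L^{-3}$. It loses at most $2L$ through (P5), and $L$ through the normalization. Hence

$$\frac{\|BQB\|'}{\Omega'}\le C_L\sum_{j=0}^2\Omega^{j-1}\|Q^{(j)}\|+\frac CL\frac{\|Q\|}\Omega. \tag{26}$$

Only three static matrices remain to be controlled.

### B. Extraction of the renormalized couplings

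Set $\|\nu\|_k=\sup_x|\nu_x|/(\mu_x+\mu_{x+1})$ at frequency $\Omega_k$. By Eq. (11),

$$K_x\rho_x\rho_{x+1}e^{\ell(x,x+1)}\le\Omega. \tag{27}$$

So $A[\nu]$, placed between two kernels with the envelope (17), has norm $\lesssim\Omega\|\nu\|_k$. We maintain the decomposition

$$Q_k^{(0)}=F_kA[\nu_k]F_k+Y_k, \tag{28}$$

where $F_k$ is taken at $\omega=0$.

Choose $e_x>0$ with $K_xe_xe_{x+1}=1$. Then

$$\frac{\psi_{z+1}}{e_{z+1}}-\frac{\psi_{z-1}}{e_{z-1}}=e_z(A\psi)_z. \tag{29}$$

In each term $Y(x,y)\psi_x\psi_y$, use Eq. (29) repeatedly to move $y$ to $x+1$, or to $x-1$ at the right end. This gives

$$Y=A[n]+AT+T^TA,\qquad n_x=\tfrac12e_x(Ye)_x, \tag{30}$$

with the contribution of the last site added to the last bond.

For opposite parities, $e_xe_y=Z_{(x,y)}(0)/(K_x\cdots K_{y-1})$. By Eq. (13), this is at most $2\rho_x\rho_ye^\ell/\Omega$. Therefore $\|n\|_k\lesssim\|Y\|/\Omega$.

To bound $T$, take $f=u$ or $v$. By Eq. (29), the sum of $e_zf_z$ along the displacement is at most $(f_y/e_y+f_{x+1}/e_{x+1})/\Omega$. Eq. (11) gives $\mu_xK_xf_{x+1}\le\Omega f_x$. Consequently

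$$\sum_z|T(z,x)|f_z\lesssim f_x\|Y\|/\Omega.$$

With (P3) and Eq. (17), this implies $\|BTB\|'\le C_L\|Y\|/\Omega$.

The difference $F_kA[\nu_k]F_k-A[\nu_k]$ also has the form $AT+T^TA$, with $T=\frac12A^{-1}(F_k-1)A[\nu_k](F_k+1)$. Here $A^{-1}(F_k-1)$ is a regular function of $A$. By Eq. (27), this contribution satisfies $\|BTB\|'\le C_L\|\nu_k\|_k$.

### C. Elimination of the redundant terms

Let $\widehat T=BTB$, where $T$ is the sum of the two contributions. Since $A=D-\omega$, the term $\psi^TA\widehat T\psi$ equals $\psi^TD\widehat T\psi$ up to a term proportional to $\omega$. The latter expression is redundant in the sense of Wegner [15]. The change of variables $\psi\to(1-B\widehat T)\psi$ in the measure $d\mu_{GB}$ removes it:

$$V_{k+1}(\psi)=\widetilde V_{k+1}\big((1-B\widehat T)\psi\big)-\psi^TD\widehat T\psi+\tfrac12\psi^T\widehat T^TDB\widehat T\psi. \tag{31}$$

The Jacobian is the exponential of a convergent trace. The extra factor per leg is absorbed by the parameter $2h$ in Eq. (24).

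Eq. (28) now holds at step $k+1$, with $\nu_k+n_k$ as its new coupling. We provisionally replace this coupling by a freely prescribed $\nu_{k+1}$. The flow is exact when

$$\nu_k=-\sum_{j=k}^{k_*-1}n_j. \tag{32}$$

### D. Bounds on the flow

Let $\|\nu_k\|_k\le\varepsilon r^k$ and $\lambda\le\varepsilon^2$, with complex values allowed. For $\varepsilon$ small, we show by induction that

$$\|U_k\|_h+\|Y_k\|/\Omega_k\le C_L\varepsilon^2r^k,\qquad\|Q_k\|/\Omega_k\le C_L\varepsilon. \tag{33}$$

The integration of $C_{-1}$ gives these bounds at $k=0$, and Eq. (24) propagates the bound on $U$. All the terms linear in $Q_k^{(0)}$ have been extracted or eliminated, so

$$\|Y_{k+1}\|'/\Omega'\le C_L\left[\|U_k\|_h+(\|\nu_k\|_k+\|Y_k\|/\Omega)^2\right].$$

For the next two coefficients, with $B$ and $C_k$ at $\omega=0$,

$$Q_{k+1}^{(1)}=BQ_k^{(1)}B+\chi_{k+1}^{(1)},\qquad Q_{k+1}^{(2)}=B\big(Q_k^{(2)}-Q_k^{(1)}C_kQ_k^{(1)}\big)B+\chi_{k+1}^{(2)}. \tag{34}$$

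Every term of $\chi^{(j)}$ contains $U$, $Y$, $\nu$ or $T$. Thus $\|\chi_k^{(j)}\|\le C_L\varepsilon r^k\Omega_k^{1-j}$, including the initial values at $k=0$.

Set $\Pi_{j,k}=F_{j+1}\cdots F_k$ at $\omega=0$. This symmetric nonnegative matrix multiplies $u$ and $v$ at frequency $\Omega_k$ by at most $\prod_{l\le k}(1-\Omega_k^2/\Lambda_l^2)^{-10}\le C$. Hence $\|\Pi_{j,k}\|\le C$ at that frequency. By (P5),

$$Q_k^{(1)}=\sum_{j\le k}\Pi_{j,k}\chi_j^{(1)}\Pi_{j,k}$$

has norm at most $C_L\varepsilon$. In the same way, the sources $\chi^{(2)}$ contribute at most $C_L\varepsilon/\Omega_k$ to $Q_k^{(2)}$.

The nonlinear term of Eq. (34) must be summed before it is estimated. For two sources $\chi_i^{(1)}$ and $\chi_j^{(1)}$ with $i\le j$, the operator between them is $\Pi_{i,j}$ times

$$\sum_{l=j}^{k-1}\Pi_{j,l}^2C_l=A^{-1}(1-\Pi_{j,k}^2F_k)-A^{-1}(1-F_j). \tag{35}$$

Use $A^{-1}(1-\Gamma_\Lambda)=-A\Gamma_\Lambda/\Lambda^2$ and telescope each product, starting from the lowest frequency. In the first term of Eq. (35), every summand contains $A\Gamma_{\Lambda_k}$, and the total norm is $\lesssim\Lambda_k\sum_{l\le k}\Lambda_l^{-2}\lesssim1/\Omega_k$. The second term has ten summands, each $\lesssim1/\Omega_k$ by (P5).

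Therefore $\|Q_k^{(2)}\|\le C_L\varepsilon/\Omega_k$, and Eq. (26) closes the induction.

### E. Choice of the counterterms

The right side of Eq. (32) is analytic in the sequence $(\nu_k)$. It maps the ball of radius $\varepsilon$ into the ball of radius $C_L\varepsilon^2$, so Cauchy's estimate makes it a contraction.

The fixed point is analytic in $g$, real for real $g$, and zero at $g=0$. By the Schwarz lemma, $\nu_k$, $Y_k/\Omega_k$ and $U_k$ are in fact of size $C_L\lambda r^k$, and $Q_k/\Omega_k$ is of size $C_L\lambda$.

The last integration converges by Eq. (22). The partition function is thus the exponential of an analytic function. It has no zero for complex $g$ obeying Eq. (2) with $\lambda$ below an absolute constant.

From now on, $L$ is absorbed into the absolute constants.

## VI. From the partition function to the whole spectrum

### A. Zero-temperature limit and inversion

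We now write $K^*$ for the reference couplings. Appendix B proves that, uniformly in $\beta$,

$$\Big\|\frac{\partial\nu_0}{\partial\ln K_y^*}\Big\|_{\ell^1}\le C\lambda,\qquad\|\nu_0-\nu_0^{\rm cut}\|_{\ell^1}\le C\lambda. \tag{36}$$

The first bound also holds if the interactions containing the bond $y$ are scaled with it.

By Arzelà–Ascoli and a diagonal argument, $\nu_0$ converges along one sequence $\beta\to\infty$, for all chain lengths. Its limit $\nu(K^*,g)$ satisfies Eq. (36) in Lipschitz form.

Given the bare couplings $K$, we solve

$$\varphi=-\ln\big(1+\nu(Ke^\varphi,g)\big). \tag{37}$$

This map preserves the box $|\varphi_x|\le\ln2$, and is an $\ell^1$ contraction with constant $C\lambda$. Replacing $K$ by $Ke^\varphi$ in Eq. (2) only changes $\lambda$ and $\kappa$ by constant factors.

The solutions for the two pieces of a cut chain solve Eq. (37) up to $C\lambda$ in $\ell^1$, which proves Eq. (4). The same contraction gives $\|\partial\varphi/\partial\ln K_y\|_{\ell^1}\le C\lambda$.

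### B. Excitation energies at complex coupling

Zero-free regions are known to control spectral gaps [16]. Here they control every level.

Let $H(z)$ have the interactions $zg$ and the couplings $K^*(1+\nu(K^*,zg))$. This family is analytic for $|z|<z_0=c/\lambda$ and Hermitian for real $z$. It interpolates between the free chain $H(0)$ and the physical chain $H(1)$.

We may assume that $H(0)$ has simple spectrum. This holds for a dense set of $K^*$, and Eq. (3) passes to limits because $\nu$ is continuous.

The free energies of Section V are analytic in the disc, with real parts locally bounded below. A subsequence therefore converges to an analytic function $E_0(z)$. It equals the ground-state energy on the real axis, so it is an eigenvalue throughout the disc.

Two eigenvalues cannot have equal real parts on an open set. Their difference would be an imaginary constant, and the discriminant, or its shifted version, would vanish identically, which is impossible at $z=0$. So for a dense set of $z$, a single eigenvalue dominates the partition function. By continuity, ${\rm Re}\,E_0(z)$ is everywhere the smallest real part in the spectrum.

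The function $\max_{a\ge1}{\rm Re}(E_0-E_a)$ is subharmonic: it is continuous, and is a maximum of harmonic functions away from isolated branch points. It is nonpositive, and negative at $z=0$, so it is negative everywhere. Consequently

$$\Phi(z)=\max_{a\ge1}\big|\arg\big(E_a(z)-E_0(z)\big)\big|$$

is subharmonic, is at most $\pi/2$, and vanishes on the real axis. The maximum principle in the half-disc gives

$$\Phi(z)\le C|{\rm Im}\,z|/z_0\qquad(|z|\le z_0/2). \tag{38}$$

By Rellich's theorem, the eigenvalues can be labelled analytically near each real point. Dividing Eq. (38) by ${\rm Im}\,z\to0$ gives

$$\Big|\frac d{dz}\ln(E_a-E_0)\Big|\le C\lambda,$$

with a constant independent of the dimension. The ordered levels inherit this Lipschitz bound. Integration from $0$ to $1$ proves Result A.

## VII. Application to RSRG-X and to random chains

### A. Accuracy of the decimation

The following argument is a simple case of the analysis of pivoted elimination in Ref. [17]. The rule (5) is the exact change of variables

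$$\phi_x=\psi_x-\frac{K_{x+1}}{K_x}\psi_{x+2},\qquad\phi_{x+1}=\psi_{x+1}-\frac{K_{x-1}}{K_x}\psi_{x-1},$$

in which both ratios are at most one.

After all the decimations, $\phi=(1-J)\psi$. The matrix $J$ is nilpotent and has at most one nonzero entry per row, of size at most one. Hence $\|1-J\|\le1+\sqrt{2N}$ and $\|(1-J)^{-1}\|\le2N$ in operator norm.

The single-fermion energies and the decimated couplings, both ordered, therefore agree within a factor $(2N)^2$. So do their ordered subset sums. With Eq. (3), this proves Result B.

### B. Distribution of the gap

Set $X(x)=\sum_{j\le x}(-1)^j\ln K_j^*$. The nonzero entries of $A^{-1}$ have modulus $e^{X(y-1)-X(x-1)}$, with $x$ odd, $y$ even and $x<y$. This is the familiar link between the gap and a random walk [18]. The norm of $A^{-1}$ lies between its largest entry and $N$ times that entry, so Eq. (3) gives

$$-\ln(E_1-E_0)=\max_{x\ {\rm odd}\,<\,y\ {\rm even}}\big[X(y-1)-X(x-1)\big]+O(\ln N). \tag{39}$$

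Write $X=X_0+W$, where $X_0$ is the bare random walk and $W(x)=\sum_{j\le x}(-1)^j\varphi_j$. Eq. (4) has three consequences.

(i) Up to $O(\lambda)$, an increment of $W$ equals its value for the isolated interval. Increments over disjoint intervals are thus independent up to bounded errors.

(ii) Changing $K_j$ and $(\xi_{j,k})_k$ changes $W$ by $O(\lambda)$, since cutting the bond $j$ removes both. By McDiarmid's inequality, an increment over $b$ bonds is sub-Gaussian with variance parameter $O(\lambda^2b)$.

(iii) Shifting an interval by one bond changes the increment by $O(\lambda)$ and reverses the sign of its mean. This mean is therefore $O(\lambda)$.

Let $s_b$ be the variance of the increment of $X$ for an isolated interval of even length $b$. By (i), $s_{a+b}=s_a+s_b+O(\sqrt{a+b})$, so $s_b/b$ has a limit $\sigma_*^2$. By (ii), $\sigma_*=\sigma+O(\lambda)$.

The increment is monotone in each $\ln K_j$, with slope at least $1-C\lambda$ in modulus. Projecting on these independent variables gives $\sigma_*\ge(1-C\lambda)\sigma$.

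Divide the chain into blocks of even length of order $N^{3/4}$. The cuts and the means contribute $O(N^{1/4})$. The normalized squares of the block variables are uniformly integrable, by (ii) and the finite variance of $\ln K$. Lindeberg's theorem therefore gives independent Gaussian increments in the limit. Tightness follows from (ii), (iii) and Donsker's theorem for $X_0$.

Thus $X(2Ns)/(\sigma_*\sqrt{2N})$ converges to a standard Brownian motion $\mathcal B$. By Eq. (39), the rescaled logarithm of the gap converges to $\max_{s\le s'\le1}(\mathcal B_{s'}-\mathcal B_s)$. By Lévy's identity, this has the law of $\max_{[0,1]}|\mathcal B|$, which is Eq. (8). This proves Result C.

## VIII. Conclusion

The renormalization of the weakly interacting Majorana chain has been carried out to all orders, for arbitrary couplings. Three points should be retained.

(a) The higher-order couplings generated in Ref. [4] are irrelevant for the logarithms of the excitation energies. Their effect, up to $O(\lambda)$, is a quasi-local correction $K\to K^*$, after which the free decimation rule has the error bound of Eq. (6).

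(b) At weak coupling, the gap of the self-dual random chain obeys the infinite-disorder law for both signs of the interaction. This agrees with Refs. [2,7], and excludes a departure from this law at arbitrarily small repulsion, as the instability proposed in Ref. [6] would imply. The constant $\lambda_0$ has not been estimated, so the finite couplings used in these simulations are not covered.

(c) Eq. (3) is a relative bound on energies. It does not resolve the level spacing at finite energy density and does not construct Local Integrals of Motion. It therefore makes no claim about Many-Body-Localization or the instability of Ref. [8].

## Appendix A: Proof of the contraction estimate

### 1. Pauli inequality

A monomial with legs $p_i=(x_i,\tau_i)$ is mapped to the kernel $\det[f_i(q_j)]$, where $f_i=B(p_i,\cdot)$.

Call *cluster* a set of sites together with a time slab of height at most $1/\Omega'$. For a point $q$, let $D_t$ be its distance to the $t'$-range of the sites, $D_d$ its $d'$-distance to their hull, and $D_\tau$ its distance to the slab in units of $1/\Omega'$. Set

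$$W=e^{D_t+D_\tau},\qquad k=e^{-cD_d-D_\tau},\qquad\mathfrak m=\int\Omega'\mu'k\lesssim1+d'({\rm hull}).$$

The inequalities of Cauchy–Schwarz and Hadamard give

$$\frac1{m!}\int|\det f_i(q_j)|\prod_j\rho'(q_j)W(q_j)\,dq_j\le\Big(\frac{\mathfrak m^m}{m!}\Big)^{1/2}\prod_ia_i,\qquad a_i^2=\int\frac{|f_i|^2W^2}{\Omega'k}. \tag{A1}$$

By Eq. (17), $a_i\lesssim\rho'_{x_i}$ for legs in the cluster. For new legs attached to the cluster, the new tree weight is at most $C^me^{{\rm range}\,t'}\prod W$.

To keep one point $(x,0)$ fixed as in Eq. (21), expand the determinant along its row. That row supplies the factor $e^{-cd'(x,x_i)-\Omega'|\tau_i|}$.

Let $\mathfrak g$ be the ratio of the resulting bound for a monomial to its old weight $e^{|P|}\prod\rho$. If $\mathfrak g\le\mathfrak g(y)$, where $y$ is the site of the leg in that row, the norm is multiplied by at most

$$Cm\,L\,\sup_x\sum_y\mu_ye^{-cd'(x,y)}\,\mathfrak g(y). \tag{A2}$$

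When the hull has bounded $d'$-length, $y$ may be the site of any leg.

### 2. Long monomials

Let $\tau_P$ be the total vertical length of the shortest tree. If $\Omega'\tau_P\le1/4$, we use a single cluster. Otherwise we cut the tree along a time grid of spacing $1/\Omega'$. Averaging over shifts of the grid shows that at most $1+\Omega'\tau_P$ clusters are needed.

The sum of their old $t$-ranges is at most the horizontal length of the tree. By (P4), the two sites that realize the new range of a cluster span its hull up to a bounded $d'$-distance. Then (P3) gives

$${\rm range}\,t'\le{\rm range}\,t-(d'_i-C)\ln L,$$

where $d'_i$ is the $d'$-length of the hull of cluster $i$.

Combine this with Eq. (A1) and $(\mathfrak m^m/m!)^{1/2}\le\delta^me^{\mathfrak m/2\delta^2}$. For $L$ large, after renaming $\delta$,

$$\mathfrak g\le\delta^m\,e^{-\Omega\tau_P}\prod_iL^{C-d'_i/2}\le\delta^m\,e^{-\Omega\tau_P/2}L^{C-\sum_id'_i/2}. \tag{A3}$$

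The sum in Eq. (A2) costs only $CL^2$. So Eq. (23) holds for monomials with $\Omega'\tau_P>1/4$, or with a hull longer than a sufficiently large absolute constant.

The same argument, applied to the smoothed legs only, proves the statement following Eq. (23).

We call the remaining monomials *short*, and fix a large number $M$.

### 3. Short monomials with a leg such that $\alpha\ge M/L$

Take two legs at sites $x,y$ of the same parity, and set $f=\delta_y-\delta_x\,\Gamma_{\Lambda'}(x,y)/\Gamma_{\Lambda'}(x,x)$. By Eqs. (11), (13) and (14), and since the hull is short,

$$\langle f,\Gamma_{\Lambda'}f\rangle\lesssim\mu'_y(1-e^{-2\ell'}).$$

Between $x$ and $y$, Cauchy–Schwarz gives $|\Gamma_{\Lambda'}f|\lesssim\rho'\langle f,\Gamma_{\Lambda'}f\rangle^{1/2}$. Outside this interval, $\Gamma_{\Lambda'}f$ is proportional to the decaying solution. Moreover, $B$ is $\Gamma_{\Lambda'}$ times a kernel with the envelope (17).

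The time difference between the two legs is handled by $\partial_\tau B$. Subtracting one column of the determinant from the other thus multiplies its bound by

$$\pi_{xy}=\sqrt{1-e^{-2\ell'(x,y)}}+\Omega'\tau_P.$$

By (P2), $\alpha_x\alpha_y\pi_{xy}^2e^{\ell'-\ell}\lesssim L^{-2}(1+\Omega\tau_P)^2$.

Choose three legs that include the two extremes of $t'$. The range of three numbers is half the sum of their mutual distances. There are two cases.

- If the parities are mixed, multiply the square roots of the last inequality and of the two inequalities (P1).
- If the parities are equal, subtract columns for both consecutive pairs. Multiply the square roots of the two corresponding inequalities, and use $\ell'\le\ell$.

In both cases,

$$\alpha_1\alpha_2\alpha_3\Big(\prod\pi\Big)e^{{\rm range}\,t'-{\rm range}\,t}\lesssim L^{-2}(1+\Omega\tau_P)^2. \tag{A4}$$

The old time weight absorbs the last factor. A fourth leg contributes at most $\bar\alpha=\max_i\alpha_{x_i}\ge M/L$. Hence

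$$L\mathfrak g\le\frac{C^m}{\sqrt{m!}}\,\frac{\bar\alpha}L\le\frac{C^m}{\sqrt{m!}}\,\frac{\bar\alpha^2}M.$$

In Eq. (A2), choose the leg that realizes $\bar\alpha$. Since $\mu_y\alpha_y^2=\mu'_y$, the sum is bounded. This proves Eq. (23) for these monomials when $M$ is large.

### 4. Short monomials with all $\alpha\le M/L$

Take $L\ge M^2$. Bound the determinant by the permanent, and the exponential of the new $t'$-range by $\sum_{i\ne j}e^{t'(q_i)-t'(q_j)}$. The two weighted legs gain $C/L$, by (P1) or (P2).

Since $m\ge4$, some leg $z$ is neither weighted nor fixed. Its integration gives at most $C\,\Psi_z$, where $\Psi=\Gamma_{\sqrt{15}\Omega'}^{10}\,\rho'$. Therefore

$$L\mathfrak g\le C^m(M/L)^{m-3}\,\Psi_z/\rho_z.$$

Because $\mu\le L^2\mu'$, Cauchy–Schwarz in Eq. (A2) reduces the claim to

$$\sup_x\sum_{z:\ \alpha_z\le M/L}\Psi_z^2\,e^{-cd'(x,z)}\longrightarrow0\qquad(L\to\infty). \tag{A5}$$

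For $\omega\in[4\Omega',\Omega]$, the matrix $\Gamma_\omega^{-1}\Gamma_{\sqrt{15}\Omega'}^{10}$ is a convex combination of the ninth and tenth powers of $\Gamma_{\sqrt{15}\Omega'}$. Hence $\Psi\lesssim\Gamma_\omega\rho'$.

In the next lines, $\rho$, $\mu$ and $d$ are taken at $\omega$. By (P3), $\Gamma_\omega(z,y)\lesssim\rho_z\rho_ye^{-cd}$. Hölder's inequality then gives

$$(\Gamma_\omega\rho)_z\le\Big(\sum_y\Gamma_\omega(z,y)^2\Big)^{1/4}\Big(\sum_y\Gamma_\omega(z,y)^{2/3}\rho_y^{4/3}\Big)^{3/4}\lesssim\rho_z\,\vartheta_z^{1/4},$$

where $\vartheta_z=\Gamma_\omega^2(z,z)/\mu_z=1-\frac12\omega\partial_\omega\ln\mu_z$. Cauchy–Schwarz now yields

$$\Psi_z^2\lesssim\vartheta_z(\omega)^{1/4}\sum_y\mu_z\,\mu'_y\,e^{-cd(z,y)}. \tag{A6}$$

For the sites in Eq. (A5),

$$\int_{\Omega'}^\Omega\vartheta_z\,\frac{d\omega}\omega=\ln(L\alpha_z)\le\ln M.$$

So $\vartheta_z\lesssim\ln M/\ln L$ on at least half of the logarithmic range of $\omega$. Average Eq. (A6) over that half, and enlarge the average to the whole range. Summing over $z$, and then over $y$, bounds Eq. (A5) by $C(\ln M/\ln L)^{1/4}$. This completes the proof of Eq. (23).

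## Appendix B: Locality of the renormalized couplings

### 1. Summed norm

Let $|V|$ be defined as in Eq. (21), with $\sup_x\mu_x^{-1}$ replaced by $\sum_x$.

The estimates of Appendix A bound each monomial separately and show $L\mathfrak g\le\frac r2\delta^m$, so Eq. (23) also holds for $|\cdot|$. Rooting the trees at a marked vertex gives Eq. (22) with one summed norm and $j-1$ ordinary norms. The same applies to products of quadratic kernels and to Eq. (30), with $\nu$ measured in $\ell^1$.

For quadratic terms, one has

$$|BQB|'\le C_0|Q|,$$

with $C_0$ independent of $L$. For opposite parities this is (P1). For equal parities the kernel is odd in time, so one derivative acts on $B$ and compensates the factor $L$. We fix $r=1/(8C_0)$, with $C_0\ge1$.

A factor $e^{-cd(x,y)}$, with $y$ fixed, converts an ordinary norm into a summed norm. By (P3), such a factor is available at the next scale for any monomial or line whose hull comes within a bounded $d$-distance of $y$.

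### 2. Variation of one coupling

Let $\delta$ denote $\partial/\partial\ln K_y$. The resolvent identity inserts $\delta A$, which is supported on the bond $y$, into the products that define $B$ and $C_k$.

Between two envelopes, this insertion is bounded by Eq. (27). Next to an outer resolvent, use Eq. (11) in the form

$$K_y\rho_yu_{y+1}\le\Omega e^{t_y},\qquad K_y\rho_yv_{y+1}\le\Omega e^{-t_y}.$$

Time derivatives commute with $\delta A$, and can be moved to the side with more factors $S$. Thus the variation of each kernel obeys the original bound, with an extra factor $e^{-cd(x,y)}$.

In Eq. (30), only terms whose hull contains the bond $y$ vary, and their logarithmic derivative is bounded. A varied covariance is extracted from the Pfaffian as one explicit line, which is then used as the root.

### 3. Cut of one bond

Consider the piece to the left of the bond $y$; the other piece is symmetric. Call a site $x$ of this piece *far* if $d(x,y)$ exceeds a large constant. The set of far sites shrinks as $k$ increases.

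The resolvent identity and Eq. (11) give

$$\omega\,|R_\omega-R_\omega^{\rm cut}|(x,x')=u_xu_{x'}e^{-2t_{y+1}},\qquad v_x^{\rm cut}=v_x\big(1\pm e^{-2(t_{y+1}-t_x)}\big),$$

where $u$ has the same normalization in both chains. By Eq. (14) and (P4), $t_{y+1}-t_x\ge cd(x,y)-C$ on far sites. So the two norms are equivalent there, up to a factor smaller than 2 per leg, which the parameter $2h$ absorbs.

For the factors $S$, the two heat kernels differ only through paths that reach the last site $z$ of the relevant parity before the cut. Their Laplace transform is $\Gamma(x,z)\Gamma(z,x')/\Gamma(z,z)$, in each chain. Hence the differences of the kernels again gain $e^{-cd(x,y)}$.

Let $\delta V_k$ be the difference of the two flows, restricted to monomials with all legs far. A tree that involves any other point must contain a vertex or a line that touches or crosses the neighborhood of the cut. It is bounded in the summed norm of its own chain, by rooting it there.

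The remaining trees are compared by linear interpolation of their vertices and covariances. Eq. (30) is identical for the two chains on far monomials. The sites that are not far carry a bounded total of $\mu$, so they contribute at most $C_L\lambda r^k$ to the $\ell^1$ norm of $n_k$.

### 4. Recursion

In both comparisons, let $U_k^\delta$, $Y_k^\delta$, $Q_k^\delta$ and $\nu_k^\delta$ be the summed norms of the variations. Set

$$s_k=1+U_k^\delta+Y_k^\delta+Q_k^\delta+\nu_k^\delta.$$

The explicit variations of the kernels act as sources, proportional to the ordinary norms of Section V E. Eqs. (24), (25), (31) and (32) give

$$\begin{aligned}U_{k+1}^\delta&\le r\,U_k^\delta+C_L\lambda r^ks_k,\\ Y_{k+1}^\delta&\le C_LU_k^\delta+C_L\lambda r^ks_k,\\ Q_{k+1}^\delta&\le(C_0+C_L\lambda)\,Q_k^\delta+C_L\big(\lambda+U_k^\delta+Y_k^\delta+\nu_k^\delta+\nu_{k+1}^\delta\big),\\ \nu_k^\delta&\le C_L\sum_{j\ge k}\big(Y_j^\delta+\lambda r^j\big).\end{aligned}$$

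Initially, $U_0^\delta+Y_0^\delta\le C_L\lambda s_0$ and $Q_0^\delta\le C_L(\lambda+\nu_0^\delta)$. These bounds include the variation or removal of the interactions containing the bond $y$.

Let $\Sigma=\max_{k\le k_*}(2C_0)^{-k}s_k$, which is finite. Since $2C_0r=1/4$, the recursions imply

$$U_k^\delta+Y_k^\delta+\nu_k^\delta\le C_L\lambda\Sigma\,2^{-k},\qquad Q_k^\delta\le C_L\lambda\Sigma\,(2C_0)^k.$$

Thus $\Sigma\le1+C_L\lambda\Sigma$, so that $\Sigma\le2$ for small $\lambda$. It follows that $\nu_0^\delta\le C_L\lambda$, which is Eq. (36).
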